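\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HS}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\pin}{\mathrm{pin}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Murphy's Law for Conformally Flat Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every real singularity defined over $\Q$ occurs, up to a smooth factor, in the deformation space of a closed conformally flat manifold of any given dimension $m\geq 5$. The manifolds are quotients of simply connected domains in the sphere. Along the way, we realize every compact real algebraic set defined over $\Q$ as a union of entire components of a character variety in $\mathrm{Isom}(\HS^4)$, all of whose points are convex cocompact.
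\end{abstract}

\maketitle

\section{Introduction}

A \emph{conformally flat structure} on an $m$-manifold $M$ is an atlas of charts in $S^m$ whose transition maps are M\"obius transformations. It has a holonomy $h:\pi_1(M)\to O^+(m+1,1)$. If $M$ is closed, the Ehresmann--Thurston principle \cite{Goldman} identifies the nearby developing maps, up to isotopy, with a neighborhood of $h$ in $\Hom(\pi_1(M),O^+(m+1,1))$. The germ of this real analytic space at $h$, nilpotents included, is the \emph{deformation germ} of $M$. We call $M$ \emph{Kleinian} if it is the quotient of a domain $\Omega\subset S^m$ by a discrete group of M\"obius transformations.

Johnson and Millson \cite{JM} discovered that deformation germs can be singular, by bending hyperbolic manifolds along intersecting hypersurfaces. This raises the problem of determining which singularities occur; the subject is surveyed in \cite{Ksurvey}. For many moduli spaces every singularity occurs \cite{Mnev}, a phenomenon that Vakil \cite{Vakil} named Murphy's law. Kapovich and Millson found non-quadratic singularities for representations of hyperbolic $3$-manifold groups \cite{KM96}, and proved Murphy's law for representations of Artin groups \cite{KM98} and of $3$-manifold groups \cite{KM17}. The representations in these constructions are not discrete and faithful, and they do not come with geometric structures.

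Our main result solves the problem, up to smooth factors, in all dimensions from five on. For a scheme $X$ over $\Q$ we regard $X(\R)$ as a real analytic space, with its nilpotents.

\begin{theorem}\label{main}
Let $m\geq5$, let $X$ be an affine scheme of finite type over $\Q$, and let $x\in X(\R)$. There is a closed Kleinian $m$-manifold $\Omega/\Gamma$, with $\Omega$ simply connected, whose deformation germ is isomorphic to $(X(\R),x)\times(\R^a,0)$ for some $a$.
\end{theorem}

In particular, the holonomy of these manifolds is discrete and faithful. The groups come from the following global statement, in which there is no additional smooth factor.

\begin{theorem}\label{global}
Let $G=\mathrm{Isom}(\HS^4)$, and let $X$ be an affine scheme of finite type over $\Q$ with $X(\R)$ compact and non-empty. There is a finitely presented torsion-free group $\Gamma$ such that $\Hom(\Gamma,G)$ has an open and closed subspace that is $G$-equivariantly isomorphic to $G\times X(\R)$ and consists of faithful convex cocompact representations.
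\end{theorem}

Every closed smooth manifold is diffeomorphic to a real algebraic set with rational equations \cite{GS}. So every closed connected manifold is homeomorphic to a component of some $\Hom(\Gamma,G)/G$ which, like Teichm\"uller space, contains only discrete faithful representations. Nothing similar happens in $\HS^3$, where the representation variety is smooth at non-elementary convex cocompact representations \cite[Chapter 8]{Kbook}.

The idea of the proof is to build a mechanical linkage out of round balls in $S^3$. Its rigid parts are cut from convex unions of right-angled $120$-cells. The technique of forming such a union and reflecting in its sides is due to Scott \cite{Scott}; it was extended to the $120$-cell in \cite{ALR} and made quantitative in \cite{Patel}. Rigidity comes from a theorem of Kerckhoff and Storm \cite{KS}. The parts rotate about a common axis, and their motion imitates the straightedge constructions of von Staudt, which are also the basis of \cite{Mnev} and \cite{KM98}. This gives Theorem \ref{global} in Section 6.

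When the group is made to act on $S^m$, it acquires many unwanted bending deformations. In Section 7 we remove them by a twist in the normal directions, which we find using Kielak's fibering theorem \cite{Kielak}. This last step requires $m\geq 5$, and we do not know whether Theorem \ref{main} holds for $m=3$ or $m=4$.

\section{Preliminaries}

Let $V=\R^{4,1}$, let $G=O^+(V)$, and let $\g$ be its Lie algebra. A unit vector $e\in V$ determines a reflection $\sigma_e$, a wall $e^\perp\cap\HS^4$, and a closed half-space $H(e)=\{p:\langle p,e\rangle\geq0\}$. The ideal boundary of $H(e)$ is a closed round ball $B(e)\subset S^3$.

\medskip
\noindent{\bf Definition.} A \emph{packing} is a finite set $E$ of unit vectors, any two of which are orthogonal or have disjoint balls. We write $W_E$ for the group generated by the $\sigma_e$, $e\in E$. A packing is \emph{spanning} if it contains five linearly independent vectors with pairwise disjoint balls.
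\medskip

A point on the walls of a maximal orthogonal subset of $E$ lies in no other $H(e)$. Hence the $H(e)$ are the outer half-spaces of a right-angled polyhedron, and no two of its walls are asymptotic. It follows that $W_E$ is the right-angled Coxeter group defined by the orthogonality relation on $E$, and that $W_E$ is convex cocompact \cite[Theorem 4.7]{DH}.

\begin{lemma}\label{central}
Let $a_1,\dots,a_k$, $k\geq3$, be linearly independent unit vectors with pairwise disjoint balls, and let $\Delta$ have finite index in the group generated by their reflections. An element of $\g$ fixed by $\Delta$ annihilates every $a_i$. If $k=5$, the centralizer of $\Delta$ in $G$ is trivial.
\end{lemma}

\begin{proof}
The group $\Delta$ contains a non-trivial power $\gamma$ of the translation $\sigma_{a_i}\sigma_{a_j}$, and the image of $\gamma-1$ is the plane spanned by $a_i$ and $a_j$. A linear map commuting with $\Delta$ preserves all these planes, and therefore each line $\R a_i$. If it is skew, it annihilates $a_i$. If it is an isometry, it multiplies all the $a_i$ by the same sign, because $\langle a_i,a_j\rangle\neq0$. Finally, $-1\notin G$.
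\end{proof}

\begin{lemma}\label{patch}
Let $\Delta$ be generated by subgroups $\Delta_i$, and let $\mathcal M$ be a $\Delta$-module with $H^1(\Delta_i;\mathcal M)=0$ for all $i$. Join $i$ to $j$ if $\Delta_i\cap\Delta_j$ fixes no non-zero vector. If the resulting graph is connected, then $H^1(\Delta;\mathcal M)=0$.
\end{lemma}

\begin{proof}
On $\Delta_i$, a cocycle is the coboundary of some $m_i$. The vector $m_i-m_j$ is fixed by $\Delta_i\cap\Delta_j$, so all the $m_i$ coincide.
\end{proof}

Throughout, $A$ denotes a local Artinian $\R$-algebra with residue field $\R$ and maximal ideal $\mathfrak m$, and $\widehat G(A)=\exp(\g\otimes\mathfrak m)$. We use two standard facts. A morphism of real analytic germs is an isomorphism if it is bijective on $A$-points for every $A$. If $H^0(\Delta;\g)=H^1(\Delta;\g)=0$ for a representation $\rho$, then every deformation of $\rho$ over $A$ is the conjugate of $\rho$ by a unique element of $\widehat G(A)$.

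We also need the following results, in which $b_1^{(2)}$ is the first $L^2$-Betti number.
\begin{itemize}
\item[(KS)] If $\Delta<G$ is the holonomy group of a compact orientable hyperbolic $4$-manifold with totally geodesic boundary, then $H^1(\Delta;\g)=0$ \cite{KS}.
\item[(PT)] A group generated by two subgroups with $b_1^{(2)}=0$ and with infinite intersection has $b_1^{(2)}=0$ \cite[\S7]{PT}.
\item[(K)] An infinite, finitely generated right-angled Coxeter group with $b_1^{(2)}=0$ has a finite index subgroup that maps onto $\Z$ with finitely generated kernel. This is proved in \cite{Kielak} for virtually RFRS groups, a class that includes these groups \cite{Agol}.
\end{itemize}

Now let $\mathcal T$ be the tessellation of $\HS^4$ by compact right-angled $120$-cells, and let $\Lambda$ be its reflection group. The unit normals of its walls are called \emph{roots}, and their balls \emph{root balls}. The walls form a locally finite family, and any two are orthogonal or ultraparallel. Every geodesic ray crosses infinitely many of them, so each point of $S^3$ is interior to arbitrarily small root balls. The roots span a $\Q(\sqrt5)$-form of $V$, and $\Lambda$ is commensurable with the integer points of its orthogonal group (see \cite{ALR}).

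Fix an edge of a cell. Let $n_1,n_2,n_3$ be roots of the three facets containing it, and let $s_1,s_2$ be the outer normals of the facets at its two ends. Then $B(s_1)$ and $B(s_2)$ are disjoint, and
$$V=\Pi\oplus N,\qquad \Pi=\operatorname{span}(s_1,s_2),\qquad N=\operatorname{span}(n_1,n_2,n_3),$$
is an orthogonal decomposition. A vector of $N$ is \emph{rational} if it is a rational combination of the orthonormal basis $n_1,n_2,n_3$. For $0\neq y\in N$, let $C(y)$ be the circle at infinity of the plane $\HS^4\cap(\Pi\oplus\R y)$. It meets both $B(s_1)$ and $B(s_2)$, so it is not contained in their union.

\begin{lemma}\label{roots}
Let $y\neq0$ be rational, and let $O\subset S^3-(B(s_1)\cup B(s_2))$ be an open set meeting $C(y)$. Then there is a root $p+\alpha y$, with $p\in\Pi$ and $\alpha\neq0$, whose ball lies in $O$.
\end{lemma}

\begin{proof}
By arithmeticity, the stabilizer of $\Pi\oplus\R y$ in $\Lambda$ acts cocompactly on the corresponding plane. So it contains a hyperbolic element $\gamma$ with attracting point in $O$ and repelling point outside $B(s_1)$. For large $k$ the ball of the root $\gamma^ks_1\in\Pi\oplus\R y$ lies in $O$. This root is not in $\Pi$, since the ball of a unit vector in $\Pi$ contains an end of the geodesic $\HS^4\cap\Pi$, and these ends lie in $B(s_1)\cup B(s_2)$.
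\end{proof}

\section{Thin Rigid Packings}

In this section we join prescribed root balls by a rigid packing that stays close to a prescribed connected set.

\begin{theorem}\label{bar}
Let $t_1,\dots,t_k$ be roots with pairwise disjoint balls. Let $T\subset S^3$ be a compact connected set that meets each $B(t_i)$ but none of their interiors, and let $U$ be an open neighborhood of $T$. Then there is a spanning packing $E$ of roots, containing the $t_i$, such that
\begin{enumerate}
\item the balls of all its other members lie in $U$;
\item $H^1(\Delta;\g)=0$ for every finite index subgroup $\Delta<W_E$;
\item $b_1^{(2)}(W_E)=0$.
\end{enumerate}
\end{theorem}

Choose a point $o\in\HS^4$ lying on no wall and in no $H(t_i)$, and measure diameters in $S^3$ with the visual metric from $o$. Let $\delta>0$ be small, and in particular smaller than the diameter of every $B(t_i)$. Among the $B(t_i)$ and the root balls of diameter less than $\delta$, take those that are maximal under inclusion, and let $\mathcal F$ be the set of their roots. Then $\mathcal F$ contains the $t_i$. Any two of its members are orthogonal or have disjoint balls, and the interiors of its balls cover $S^3$. Thus
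$$P=\{p\in\HS^4:\langle p,e\rangle\leq0\text{ for all }e\in\mathcal F\}$$
is a compact convex union of cells.

\begin{lemma}\label{block}
The set $\mathcal F$ is finite. Let $d$ be a root with $\langle o,d\rangle<0$ whose ball has diameter greater than $\delta$ and lies in no $B(t_i)$. Then $P_d=P\cap H(d)$ is a compact right-angled polytope, and its facets lie on the wall of $d$ and on the walls of
$$E_d=\{e\in\mathcal F:B(e)\cap B(d)\neq\varnothing\},$$
one on each.
\end{lemma}

\begin{proof}
Consider one root, or two orthogonal roots, from $\mathcal F\cup\{d\}$, and let $p$ be the projection of $o$ to the intersection of their walls. We claim that $\langle p,e\rangle<0$ for every other $e\in\mathcal F$. If $e$ is orthogonal to the chosen roots, then $\langle p,e\rangle$ is a positive multiple of $\langle o,e\rangle$. Otherwise, for some chosen root $f$, the ball $B(e)$ is disjoint from $B(f)$ or lies in its interior. In both cases $H(e)$ misses the wall of $f$, and the claim follows.

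Hence each wall of $\mathcal F$ carries a facet of $P$, so $\mathcal F$ is finite by local finiteness. Also, the wall of $d$ passes through the interior of $P$. The facet of $e\in\mathcal F$ lies in $H(d)$ if $B(e)\subset B(d)$, it is cut in two by the wall of $d$ if $e\perp d$, and it misses $H(d)$ if the two balls are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bar}]
Cover $T$ by the interiors of finitely many root balls $B(d)\subset U$, each smaller than a hemisphere and each with a point of $T$ in its interior. None of them lies in a $B(t_i)$. Now take $\delta$ small and let $E=\bigcup_dE_d$. This is a packing containing the $t_i$, and (1) holds.

Call $d$ and $d'$ adjacent if the interiors of their balls share a point of $T$; we allow $d=d'$. The adjacency graph is connected because $T$ is. If $d$ and $d'$ are adjacent, then $B(d)\cap B(d')$ contains a non-empty open set disjoint from the $B(t_i)$. Pick five points of that set not on a round $2$-sphere. As $\delta\to0$, the balls of $\mathcal F$ containing them shrink to these points, and the directions of their roots converge to five independent null lines. So $E_d\cap E_{d'}$ is spanning when $\delta$ is small.

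By Lemma \ref{block}, the translates of $P_d$ under $W_{E_d}$ form a convex set with totally geodesic boundary. Therefore every torsion-free, orientation-preserving subgroup of finite index in $W_{E_d}$ is the holonomy group of a compact manifold $Y$ as in (KS).

Let $\Delta<W_E$ have finite index, and put $\mathcal M=\g\otimes\R[W_E/\Delta]$. Apply (KS) to a subgroup of $W_{E_d}$ as above that acts trivially on $W_E/\Delta$. Restriction to a finite index subgroup is injective on cohomology, so $H^1(W_{E_d};\mathcal M)=0$. For adjacent $d,d'$, the group $W_{E_d}\cap W_{E_{d'}}$ fixes no non-zero vector of $\mathcal M$, by Lemma \ref{central}. Lemma \ref{patch} gives $H^1(W_E;\mathcal M)=0$, and Shapiro's lemma gives (2).

Finally, $\partial Y$ and the double of $Y$ are closed hyperbolic manifolds of dimensions $3$ and $4$, so both have $b_1^{(2)}=0$ \cite{Luck}. The Mayer--Vietoris sequence of the double shows that $b_1^{(2)}(Y)=0$. Hence $b_1^{(2)}(W_{E_d})=0$, and (3) follows from (PT) by induction along the adjacency graph.
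\end{proof}

\section{From Equations to Incidences}

Until the end of Section 6, $X\subset\mathbb A^n$ is defined by rational polynomials $f_1,\dots,f_l$, and $X(\R)$ is compact and non-empty. Choose homogeneous polynomials $F_i(z_0,\dots,z_n)$ of positive degree with $F_i(1,x)=f_i(x)$. They all vanish at $z=0$.

We work in the projective plane of $N$. A line is represented by a vector orthogonal to its points. Thus incidence is orthogonality, and joins and meets are cross products. Put
$$b_1=n_3,\qquad b_2=n_2-n_1,\qquad b_3=n_2+n_1,$$
and let $(a,b)$ denote the point represented by $ab_1+bb_2+b_3$. The reflection $\sigma=\sigma_{n_1}\in\Lambda$ fixes $\Pi$ pointwise and exchanges $b_2$ with $b_3$. So it carries every vertical line to a line through $(0,0)$.

\begin{lemma}\label{staudt}
There are a finite set $\mathcal V$ of labels, a subset $\mathcal C$ of constant labels, a set $\mathcal I$ of pairs of labels, and polynomial maps $u_v:\R^{n+1}\to N-\{0\}$ with rational coefficients, with the following properties.
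\begin{enumerate}
\item The map $u_v$ is constant for $v\in\mathcal C$. There are labels $0,\dots,n$ with $u_i(z)=z_ib_1+b_3$. Every label is joined to a constant label by a chain of pairs from $\mathcal I$.
\item For $\{v,w\}\in\mathcal I$, the polynomial $\langle u_v,u_w\rangle$ lies in the ideal $(F_1,\dots,F_l)$.
\item Let $z\in\R^{n+1}$. Suppose that vectors $\tilde y_v\in N\otimes A$ reduce to non-zero multiples of $u_v(z)$, that $\tilde y_v\in Au_v$ for $v\in\mathcal C$, and that $\tilde y_v\perp\tilde y_w$ for $\{v,w\}\in\mathcal I$. Then there is a unique lift $\tilde z\in A^{n+1}$ of $z$ with $\tilde y_v\in Au_v(\tilde z)$ for all $v$, and $F_i(\tilde z)=0$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The labels are the points and lines of a straightedge construction. The constants are the lines $b=0$, $a=0$, $a=1$ and $b=a$, the points at infinity of slopes $0$, $-1$ and $\infty$, and the points $(c,0)$ with $c$ equal to $0$ or to a coefficient of some $F_i$. The label $i$ is the point $(z_i,0)$, and we pair it with the line $b=0$. Each further label is the join or meet of two earlier labels. We pair it with both and let $u_v$ be the cross product.

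Using vertical lines, horizontal lines and the diagonal, we can pass from $(\alpha,0)$ and $(\beta,0)$ to $(\alpha,\beta)$ and $(1,\beta)$, and from $(\alpha,\beta)$ to $(\beta,0)$. The line of slope $-1$ through $(\alpha,\beta)$ meets $b=0$ in $(\alpha+\beta,0)$. The line through $(0,0)$ and $(1,\beta)$ meets $a=\alpha$ in $(\alpha,\alpha\beta)$. In each of these steps the two points, or the two lines, are distinct for all real $\alpha$ and $\beta$. We can therefore construct each point $(F_i(z),0)$, and we pair it with the line $a=0$.

Properties (1) and (2) hold by construction. For (3), the pairs with the line $b=0$ show that $\tilde y_i$ represents a point $(\tilde z_i,0)$. A vector orthogonal to two vectors with independent reductions is a multiple of their cross product, so inductively $\tilde y_v\in Au_v(\tilde z)$. The pairs with the line $a=0$ then give $F_i(\tilde z)=0$.
\end{proof}

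\section{Assembling the Linkage}

We now build a family of packings parametrized by $X(\R)$. The order of the choices matters: the moving parts come first, and only then do we fix the scale $z_0$.

\medskip
\emph{Step 1: The terminals.} By Lemma \ref{roots} we can choose roots
$$e_v=p_v+y_v,\qquad p_v\in\Pi,\quad 0\neq y_v\in\R u_v(0)\qquad(v\in\mathcal V),$$
so that the balls of $s_1$, $s_2$ and the $e_v$ are pairwise disjoint. Let $\ell_\varepsilon\in N$ represent the line $a=\varepsilon$. Choose one more round ball $D$, disjoint from these, whose interior meets $C(\ell_0)$.

\medskip
\emph{Step 2: The corridors.} Let $\mathcal J=\mathcal I\cup\{\gr,\pin\}$, where the two new indices stand for a ground and a pin. To each $j\in\mathcal J$ assign the balls $B(s_1)$ and $B(s_2)$, together with
\begin{itemize}
\item $B(e_v)$ and $B(e_w)$, if $j=\{v,w\}\in\mathcal I$;
\item $D$ and all $B(e_v)$ with $v\in\mathcal C$, if $j=\gr$;
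\item $D$ and $B(e_0)$, if $j=\pin$.
\end{itemize}
The complement of the interiors of the balls of Step 1 is a connected $3$-manifold. In it, choose pairwise disjoint trees $T_j$ such that $T_j$ meets exactly the balls assigned to $j$, and does so transversally at its endpoints. Choose open neighborhoods $U_j$ of the $T_j$ whose closures are pairwise disjoint and meet only the assigned balls. We also arrange that some point $\infty\in S^3$ lies outside all the balls and all the $\overline{U_j}$.

\medskip
\emph{Step 3: The moving parts.} For $j=\{v,w\}\in\mathcal I$, let $E_j$ be the packing given by Theorem \ref{bar} for the roots $s_1,s_2,e_v,e_w$ and the sets $T_j\subset U_j$.

For $z$ near $0$, let $y_v(z)$ be the multiple of $u_v(z)$ that has the same length as $y_v$ and is close to it, and put $e_v(z)=p_v+y_v(z)$. Note that $y_v\perp y_w$ for $j=\{v,w\}\in\mathcal I$. Let $R_j(z)\in SO(N)<G$ carry the normalization of the pair $(y_v,y_w)$ to the Gram--Schmidt orthonormalization of $(y_v(z),y_w(z))$. These maps are real analytic in $z$, and $R_j(0)=1$. By Lemma \ref{staudt}(2),
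\begin{equation}\label{move}
R_j(z)e_v\equiv e_v(z),\qquad R_j(z)e_w\equiv e_w(z)\pmod{F_1,\dots,F_l}.
\end{equation}

Choose $\eta>0$ so small that the following hold for $|z|<\eta$.
\begin{itemize}
\item The balls $B(s_1)$, $B(s_2)$, $B(e_v(z))$ and $D$ are pairwise disjoint and miss $\infty$. Each meets $\overline{U_j}$ only if it is assigned to $j$.
\item For $j=\{v,w\}\in\mathcal I$, the rotation $R_j(z)$ keeps the balls of $E_j-\{s_1,s_2,e_v,e_w\}$ inside $U_j$.
\item The branch of $T_{\pin}$ that ends on $B(e_0)$ can be shortened or prolonged within $U_{\pin}$ so as to end on $B(e_0(z))$.
\end{itemize}

\medskip
\emph{Step 4: The fixed parts.} Since $X(\R)$ is compact, there is a rational $\varepsilon>0$ such that $|(\varepsilon,\varepsilon x)|<\eta$ for all $x\in X(\R)$ and $C(\ell_\varepsilon)$ meets the interior of $D$. By Lemma \ref{roots}, there is a root $e_*=p_*+y_*$, with $0\neq y_*\in\R\ell_\varepsilon$, whose ball lies in the interior of $D$.

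The vector $e_0(z)$ depends only on $z_0$. Let $e_0'=p_0+y_0'$ be its value for $z_0=\varepsilon$. Adjust $T_{\pin}$ to end on $B(e_0')$, and prolong $T_{\gr}$ and $T_{\pin}$ to $B(e_*)$ by disjoint arcs in $D$. The new trees have disjoint open neighborhoods, contained in $U_{\gr}\cup D$ and $U_{\pin}\cup D$ respectively.

Using the first of these neighborhoods, let $E_{\gr}$ be the packing given by Theorem \ref{bar} for $s_1$, $s_2$, $e_*$ and the $e_v$ with $v\in\mathcal C$.

The vector $e_0'$ need not be a root of $\mathcal T$, so the pin needs an additional argument. The point $(\varepsilon,0)$ lies on the line $a=\varepsilon$, so $y_0'\perp y_*$. This line is vertical, so also $y_0\perp\sigma y_*$. Hence some $R\in O(N)$ carries the four roots $s_1,s_2,e_0,\sigma e_*$ to $s_1,s_2,e_0',e_*$. The latter are thus roots of the tessellation $R\mathcal T$. Theorem \ref{bar}, applied to $R\mathcal T$ and the second neighborhood, gives a packing $E_{\pin}$ containing them.

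\medskip
For $x\in X(\R)$, put $z=(\varepsilon,\varepsilon x)$ and
$$E(x)=E_{\gr}\cup E_{\pin}\cup\bigcup_{j\in\mathcal I}R_j(z)E_j .$$
We refer to the sets in this union as the \emph{parts}, and to $s_1$, $s_2$, $e_*$ and the $e_v(z)$ as the \emph{terminals}. By \eqref{move} and the choice of $\eta$, the set $E(x)$ is a packing whose orthogonality relation does not depend on $x$. It has the following property.

\begin{itemize}
\item[$(\ast)$] No two terminals are orthogonal. Every other vector belongs to exactly one part, and that part contains all the vectors orthogonal to it.
\end{itemize}

Let $W$ be the abstract right-angled Coxeter group of this relation, and let $W_j$, $j\in\mathcal J$, be the subgroups generated by the parts. We obtain faithful convex cocompact representations $\rho_x:W\to G$. Their limit sets miss $\infty$, because no ball of $E(x)$ contains it. Since \eqref{move} holds modulo the ideal of the $F_i$, the map $x\mapsto\rho_x$ is a morphism of analytic spaces. The restriction of $\rho_x$ to $W_{\gr}$ does not depend on $x$.

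\section{Compact Components of Representation Varieties}

We first show that the linkage has no motions other than the intended ones, even after its parts are replaced by finite index subgroups.

\begin{theorem}\label{hom}
Let $\Delta<W$ be generated by finite index subgroups $\Delta_j<W_j$, $j\in\mathcal J$. Then
$$\Phi:G\times X(\R)\longrightarrow\Hom(\Delta,G),\qquad\Phi(g,x)=g\rho_xg^{-1},$$
is an isomorphism onto an open and closed subspace.
\end{theorem}

\begin{proof}
We begin by showing that $\Phi$ is an isomorphism of germs at $(1,x)$, and hence at every point. Put $z=(\varepsilon,\varepsilon x)$, and let $\tilde\rho$ be a deformation of $\rho_x|_\Delta$ over $A$. By Theorem \ref{bar} and Lemma \ref{central}, there are unique $g_j\in\widehat G(A)$ with $\tilde\rho=g_j\rho_xg_j^{-1}$ on $\Delta_j$. After a uniquely determined conjugation we may assume that $g_{\gr}=1$.

Suppose that the parts $j$ and $k$ share a terminal $e\neq s_1,s_2$. Then $g_j^{-1}g_k$ centralizes a finite index subgroup of $\langle\sigma_{s_1},\sigma_{s_2},\sigma_e\rangle$. Lemma \ref{central}, applied to its logarithm, shows that it fixes $s_1$, $s_2$ and $e$. Every part is linked to the ground by a chain of such shared terminals, by Lemma \ref{staudt}(1). So every $g_j$ fixes $\Pi$ pointwise and preserves $N\otimes A$. Moreover, the vector
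$$\tilde y_v=g_j\,y_v(z)$$
is the same for all parts $j$ containing $e_v(z)$, and $g_{\pin}y_*=y_*$.

The $\tilde y_v$ satisfy the hypotheses of Lemma \ref{staudt}(3), which provides $\tilde z$ with $F_i(\tilde z)=0$. The pin gives $\tilde y_0\perp y_*$, that is, $\tilde z_0=\varepsilon$. Thus $\tilde z=(\varepsilon,\varepsilon\tilde x)$ for a point $\tilde x\in X(A)$ lifting $x$. We have $\tilde y_v=y_v(\tilde z)$, since these vectors are proportional and have the same norm and the same reduction.

An element of $\widehat G(A)$ is determined by its restriction to a non-degenerate hyperplane of $V$. Using the hyperplanes $\operatorname{span}(s_1,s_2,y_v(z),y_w(z))$ and $\operatorname{span}(s_1,s_2,y_0',y_*)$, we find that
$$g_j=R_j(\tilde z)R_j(z)^{-1}\quad(j\in\mathcal I),\qquad g_{\pin}=1.$$
Hence $\tilde\rho=\rho_{\tilde x}$ on each $\Delta_j$, and so on $\Delta$. The $g_j$ determine $\tilde x$, so $\Phi$ is bijective on $A$-points. It is therefore a local isomorphism.

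Next, suppose that $g\rho_xg^{-1}=\rho_{x'}$ on $\Delta$. Restricting to $\Delta_{\gr}$ and using Lemma \ref{central}, we get $g=1$. For each $i$, the group $\rho_x(\Delta)$ contains a power of $\sigma_{s_1}\sigma_{e_i(z)}$, and this element determines the plane spanned by $s_1$ and $e_i(z)$. So it determines $z_i$, and $x=x'$. Thus $\Phi$ is injective.

Finally, suppose that $\Phi(g_k,x_k)$ converges. The group $\rho_x(\Delta_{\gr})$ contains two hyperbolic elements without a common fixed point. For a fixed $o\in\HS^4$, both move the points $g_k^{-1}o$ a bounded distance, so these points remain in a compact set. Since $X(\R)$ is compact, $(g_k,x_k)$ has a convergent subsequence. The image of $\Phi$ is therefore closed.
\end{proof}

To remove the torsion, fix $\mu\geq2$ and let $\Theta<W$ be the intersection of the kernels of all homomorphisms from $W$ to groups of order at most $\mu$. This is a finite index normal subgroup contained in $[W,W]$. For a set $J$ of generators, let $\pi_J:W\to W_J$ be the retraction that kills the other generators. Then $\pi_J(\Theta)=\Theta\cap W_J$. Put
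$$\Theta_j=\Theta\cap W_j,\qquad\Gamma_\mu=\langle\,\Theta_j:j\in\mathcal J\,\rangle .$$

\begin{lemma}\label{convex}
The group $\Gamma_\mu$ is finitely presented, torsion-free and quasiconvex in $W$.
\end{lemma}

\begin{proof}
The group $\Theta$ acts freely on the Davis cube complex of $W$ \cite{Davis}. The quotient $\mathcal X$ is a compact non-positively curved cube complex with vertex set $F=W/\Theta$. The image of the Davis complex of $W_J$ is a connected subcomplex $\mathcal X_J$, whose vertex set is the image $F_J$ of $W_J$ and whose fundamental group is $\Theta\cap W_J$. The retractions descend to $F$ and satisfy $\pi_J\pi_{J'}=\pi_{J\cap J'}$. Hence $F_J\cap F_{J'}=F_{J\cap J'}$ and $\mathcal X_J\cap\mathcal X_{J'}=\mathcal X_{J\cap J'}$.

Let $\mathcal Y$ be the union of the subcomplexes $\mathcal X_j$ that correspond to the parts. Their pairwise intersections are connected, so by van Kampen's theorem the image of $\pi_1(\mathcal Y)$ in $\Theta$ is $\Gamma_\mu$.

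The link of a vertex in $\mathcal X$ is the nerve of $W$, and its link in $\mathcal Y$ is the union of the nerves of some of the parts. By $(\ast)$, a set of two or more pairwise orthogonal vectors in this union contains a non-terminal, and so lies in a single one of those parts. Thus the link in $\mathcal Y$ is a full subcomplex, and $\mathcal Y$ is locally convex. Consequently $\Gamma_\mu\cong\pi_1(\mathcal Y)$ acts freely and cocompactly on a convex subcomplex of the Davis complex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Apply Theorem \ref{hom} to $\Gamma=\Gamma_\mu$. By Lemma \ref{convex}, the restriction of each $\rho_x$ to $\Gamma$ is convex cocompact.
\end{proof}

\section{Conformally Flat Manifolds Satisfy Murphy's Law}

Let $X$ and $x$ be as in Theorem \ref{main}. Choose a rational point $x_0$ of the ambient affine space with $|x-x_0|<1$, and add a new variable $t$ and the equation $|x'-x_0|^2+t^2=1$ to those of $X$, where $x'$ denotes the old coordinates. The resulting scheme has a compact real locus, and it has the germ $(X(\R),x)$ at a point above $x$. So we may assume that $X(\R)$ is compact and use the construction above. From now on $W$ acts on $V$ through $\rho_x$.

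By Theorem \ref{bar}(3) and (K), each $W_j$ has a finite index subgroup that maps onto $\Z$ with finitely generated kernel. For large $\mu$ this subgroup contains $\Theta_j$, because $W_j$ is a retract of $W$. Fix such a $\mu$. Then there are surjections $\varphi_j:\Theta_j\to\Z$ with finitely generated kernel.

The group $\Theta\cap\langle\sigma_{s_1},\sigma_{s_2}\rangle$ is generated by a translation $c$, which belongs to every $\Theta_j$. The maps $\pi_J$ retract $\Gamma_\mu$ onto each $\Theta_j$ and onto $\langle c\rangle$. For $\varphi:\Gamma_\mu\to\Z$ and $\zeta\in\C^*$, write $\zeta^\varphi$ for the character $\gamma\mapsto\zeta^{\varphi(\gamma)}$.

\begin{lemma}\label{twist}
There is a homomorphism $\varphi:\Gamma_\mu\to\Z$, with $\varphi(c)$ odd, such that for $\mathcal M=\C$ and $\mathcal M=V\otimes\C$ we have
$$H^0(\Gamma_\mu;\mathcal M\otimes\zeta^\varphi)=H^1(\Gamma_\mu;\mathcal M\otimes\zeta^\varphi)=0$$
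for all but finitely many $\zeta$ with $|\zeta|=1$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the abelianization of $\Gamma_\mu$ modulo torsion, and consider the torus $\Hom(\mathcal H,\C^*)$. The set of its points $\chi$ with
$$H^0(\Theta_j;\mathcal M\otimes\chi)=H^1(\Theta_j;\mathcal M\otimes\chi)=0$$
is Zariski open, as one sees from the cochain complex of a finite presentation of $\Theta_j$.

This set is also non-empty. Indeed, $H^0(\ker\varphi_j;\mathcal M)$ and $H^1(\ker\varphi_j;\mathcal M)$ are finite dimensional. By the inflation--restriction sequence, the character $\zeta^{\varphi_j}$ of $\Theta_j$ has the required property unless $\zeta^{-1}$ is an eigenvalue of the generator of $\Theta_j/\ker\varphi_j$ on one of these two spaces. This character extends to a point of the torus by the retraction onto $\Theta_j$.

Hence there is a non-zero $Q\in\C[\mathcal H]$ such that the vanishing holds, for all $j$ and both modules, whenever $Q(\chi)\neq0$. Because $\langle c\rangle$ is a retract, the homomorphisms $\mathcal H\to\Z$ that are odd on $c$ form a coset of a finite index subgroup of $\Hom(\mathcal H,\Z)$. Such a coset is not contained in finitely many hyperplanes. So one of its members $\varphi$ is injective on the support of $Q$, and then $Q(\zeta^\varphi)$ is a non-zero Laurent polynomial in $\zeta$.

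The eigenvalues of $c$ on $\mathcal M$ are positive reals. If $|\zeta|=1$ and $\zeta^{\varphi(c)}\neq1$, then $c$ fixes no non-zero vector of $\mathcal M\otimes\zeta^\varphi$. Since $c$ lies in all the $\Theta_j$, Lemma \ref{patch} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z$ be the finite set of exceptional $\zeta$ in Lemma \ref{twist}. Choose a power $q$ of $2$ such that no solution of $\omega^q=-1$ lies in $Z$, and fix one solution $\omega$. Put $\Gamma=\varphi^{-1}(q\Z)$.

We claim that $\Gamma$ is generated by the groups $\Theta_j\cap\Gamma$. Let $\Gamma'$ be the subgroup they generate. Since $\varphi(c)$ generates $\Z/q$, we have $\Theta_j=\langle c\rangle(\Theta_j\cap\Gamma)$. Also $c$ normalizes $\Gamma'$, so $\Gamma_\mu=\langle c\rangle\Gamma'$. As $\langle c\rangle\cap\Gamma=\langle c^q\rangle<\Gamma'$, the claim follows. Theorem \ref{hom} now gives
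\begin{equation}\label{germ}
(\Hom(\Gamma,G),\rho_x)\cong(G,1)\times(X(\R),x).
\end{equation}

Let $k=m-3$ and $r=\lfloor k/2\rfloor$. Choose generic $\zeta_1,\dots,\zeta_r$ on the unit circle. Define $\tau:\Gamma\to O(k)$ to be the sum of the $r$ plane rotations $\zeta_i^\varphi$ and, if $k$ is odd, of the real character $\omega^\varphi=(-1)^{\varphi/q}$. Put
$$h=\rho_x\oplus\tau:\Gamma\longrightarrow O^+(V\oplus\R^k)=O^+(m+1,1).$$

\emph{The manifold.} The representation $h$ is faithful and convex cocompact, and its limit set $L$ is a proper closed subset of $S^3\subset S^m$. Let $\Omega=S^m-L$. Since $\Gamma$ is torsion-free, $M=\Omega/h(\Gamma)$ is a closed Kleinian manifold. The domain $\Omega$ is connected, and by general position every loop in it can be moved off $S^3$. The complement $S^m-S^3$ is simply connected if $m\geq6$. If $m=5$, its fundamental group is generated by a meridian, which bounds a small disc through a point of $S^3-L$. So $\Omega$ is simply connected, $\pi_1(M)=\Gamma$, and $h$ is the holonomy of $M$.

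\emph{Vanishing in the normal directions.} The image of $h$ lies in $G_0=G\times SO(2)^r$, enlarged by a factor $O(1)$ if $k$ is odd. Write $\mathfrak{so}(m+1,1)=\g_0\oplus\mathfrak q$, where $\g_0$ is the Lie algebra of $G_0$ and $\mathfrak q$ is its $G_0$-invariant orthogonal complement. As a $\Gamma$-module, $\mathfrak q\otimes\C$ is a sum of modules of two kinds:
\begin{itemize}
\item $V\otimes\zeta^\varphi$, where $\zeta$ is some $\zeta_i^{\pm1}$ or, for odd $k$, is $\omega$;
\item $\zeta^\varphi$, where $\zeta$ is some $\zeta_i^{\pm1}\zeta_j^{\pm1}$ with $i\neq j$ or, for odd $k$, some $\zeta_i^{\pm1}\omega$.
\end{itemize}
By Shapiro's lemma,
$$H^*(\Gamma;\mathcal M\otimes\zeta^\varphi)=\bigoplus_{\theta^q=1}H^*(\Gamma_\mu;\mathcal M\otimes(\theta\zeta)^\varphi).$$
For the values of $\zeta$ just listed, none of the numbers $\theta\zeta$ lies in $Z$, by the choice of $q$ and the genericity of the $\zeta_i$. Therefore $H^0(\Gamma;\mathfrak q)=H^1(\Gamma;\mathfrak q)=0$.

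\emph{The germ.} We show that the map
$$\mathfrak q\times\Hom(\Gamma,G_0)\longrightarrow\Hom(\Gamma,O^+(m+1,1)),\qquad(\xi,h')\mapsto e^{\xi}h'e^{-\xi},$$
is an isomorphism of germs at $(0,h)$. We check bijectivity on $A$-points by induction on the length of $A$. Let $I\subset A$ be a non-zero ideal with $\mathfrak mI=0$, and let $\tilde h$ be a deformation of $h$ over $A$. By induction, after a conjugation we may assume that $\tilde h$ takes values in $G_0$ modulo $I$. We can then write uniquely
$$\tilde h(\gamma)=(1+u(\gamma))\,h'(\gamma),\qquad u(\gamma)\in\mathfrak q\otimes I,\quad h'(\gamma)\in G_0(A).$$
Compare the $\g_0$ and $\mathfrak q$ components in $\tilde h(\gamma\gamma')=\tilde h(\gamma)\tilde h(\gamma')$. This shows that $h'$ is a homomorphism and that $u$ is a cocycle. By the vanishing above, $u$ is the coboundary of a unique element of $\mathfrak q\otimes I$, which completes the induction.

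It remains to identify $\Hom(\Gamma,G_0)$ near $h$. The factor $O(1)$ does not deform, and $\Hom(\Gamma,SO(2)^r)$ is an algebraic group in characteristic zero, hence smooth. By \eqref{germ}, the deformation germ of $M$ is the product of $(X(\R),x)$ with a smooth germ.
\end{proof}

The limit set $L$ has Hausdorff dimension less than $3$. So for $m\geq8$ the conformal class of $M$ contains a metric of positive scalar curvature, by Nayatani's criterion $\dim L<(m-2)/2$ \cite{Nayatani}. In these dimensions Theorem \ref{main} therefore holds within the class of conformally flat manifolds of positive scalar curvature.

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008), 269--284.

\bibitem{ALR} I. Agol, D. Long and A. Reid, \emph{The Bianchi groups are separable on geometrically finite subgroups}, Ann. of Math. 153 (2001), 599--621.

\bibitem{Davis} M. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

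\bibitem{DH} M. Desgroseilliers and F. Haglund, \emph{On some convex cocompact groups in real hyperbolic space}, Geom. Topol. 17 (2013), 2431--2484.

\bibitem{GS} R. Ghiloni and E. Savi, \emph{The Nash--Tognoli theorem over the rationals and its version for isolated singularities}, arXiv:2302.04142.

\bibitem{Goldman} W. Goldman, \emph{Geometric structures on manifolds and varieties of representations}, Contemp. Math. 74 (1988), 169--198.

\bibitem{JM} D. Johnson and J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Progr. Math. 67 (1987), 48--106.

\bibitem{Kbook} M. Kapovich, \emph{Hyperbolic manifolds and discrete groups}, Progr. Math. 183, Birkh\"auser, 2001.

\bibitem{Ksurvey} M. Kapovich, \emph{Kleinian groups in higher dimensions}, Progr. Math. 265 (2007), 485--562.

\bibitem{KM96} M. Kapovich and J. Millson, \emph{On the deformation theory of representations of fundamental groups of compact hyperbolic 3-manifolds}, Topology 35 (1996), 1085--1106.

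\bibitem{KM98} M. Kapovich and J. Millson, \emph{On representation varieties of Artin groups, projective arrangements and the fundamental groups of smooth complex algebraic varieties}, Publ. Math. IH\'ES 88 (1998), 5--95.

\bibitem{KM17} M. Kapovich and J. Millson, \emph{On representation varieties of 3-manifold groups}, Geom. Topol. 21 (2017), 1931--1968.

\bibitem{KS} S. Kerckhoff and P. Storm, \emph{Local rigidity of hyperbolic manifolds with geodesic boundary}, J. Topol. 5 (2012), 757--784.

\bibitem{Kielak} D. Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. 33 (2020), 451--486.

\bibitem{Luck} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{Mnev} N. Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. 1346 (1988), 527--543.

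\bibitem{Nayatani} S. Nayatani, \emph{Patterson--Sullivan measure and conformally flat metrics}, Math. Z. 225 (1997), 115--131.

\bibitem{Patel} P. Patel, \emph{On a theorem of Peter Scott}, Proc. Amer. Math. Soc. 142 (2014), 2891--2906.

\bibitem{PT} J. Peterson and A. Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. 185 (2011), 561--592.

\bibitem{Scott} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978), 555--565.

\bibitem{Vakil} R. Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006), 569--590.

\end{thebibliography}

\end{document}
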